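\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Nonuniqueness for Vlasov--Poisson]{Nonuniqueness with moment control for the 3D Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two distinct solutions of the three-dimensional Vlasov--Poisson system, with attractive or repulsive interaction, that have the same bounded initial distribution. Both solutions have a bounded force field and finite moments of every order. In fact they integrate $\exp(|v|^a)$ for all $a<3$. Weak solutions in the Lions--Perthame class are therefore not unique, and the exponent in Miot's uniqueness criterion is optimal. The proof propagates upper and lower barriers for the distance between the two flows through an infinite sequence of scales.
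\end{abstract}
\maketitle

\section{Introduction}
The Vlasov--Poisson system for a distribution function $f(t,x,v)\ge0$ on $\R^3\times\R^3$,
\begin{equation}\label{VP}
f_t+v\cdot\nabla_xf+E\cdot\nabla_vf=0,
\end{equation}
with force field
\begin{equation}\label{field}
E=K*\rho,\qquad \rho=\int f\,dv,\qquad K(x)=\frac{\si x}{4\pi|x|^3},
\end{equation}
describes a collisionless plasma if $\si=1$ and a stellar system if $\si=-1$. Weak solutions with bounded $f$ and finite energy were constructed by A.~Arsen'ev \cite{Ar}. P.-L.~Lions and B.~Perthame \cite{LP} showed that high velocity moments can be propagated for all time, and that the field is then bounded.

Whether such solutions are determined by their initial data has, to our knowledge, remained open. G.~Loeper \cite{Loe} proved uniqueness among solutions with bounded $\rho$. E.~Miot \cite{Miot} relaxed this to $\|\rho\|_{L^p}\le Cp$, which holds if
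\begin{equation}\label{cubic}
\iint e^{c|v|^3}f_0\,dx\,dv<\infty\quad\text{for some }c>0 .
\end{equation}
These criteria do not cover bounded data with all moments finite, or even with a finite Gaussian moment. We show that uniqueness fails for such data, and that the power $3$ in \eqref{cubic} cannot be lowered.

\subsection{Motivation and discussion}
One step of our argument resembles the blowup proof of V.~Hoang, B.~Orcan-Ekmekci, M.~Radosz and H.~Yang \cite{HORY} for a model of the Boussinesq equations. They enclose the vorticity between two power laws on a region that reaches the origin in finite time. The lower barrier forces the singularity, but it can be maintained only because the upper barrier limits the nonlocal feedback. Our barriers bound the distance between two flows, with the cascade running from small scales to large ones. Three points shape the construction.
\begin{itemize}
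\item In the hyperbolic flow scenario of \cite{KS,HORY}, the strain at a stagnation point is an integral to which all dyadic scales contribute with one sign (see also \cite{BC}). In the same way, a density of size $V^3$ spread over $L$ scales creates a field gradient of size $LV^3$. This factor $L$ is what brings us to the exponent $3$.
\item A hyperbolic point by itself does not amplify a displacement on average, because particles leave it as fast as they separate. We add a weak nonlinear force that folds the stretched set back.
\item A bounded $f$ has large density only where there are fast particles. These cross the relevant region so quickly that they are hardly affected by it. They can therefore play the role of a prescribed external force.
\end{itemize}

\subsection{Simplified picture of the mechanism}
Stage $n$ has a length scale $\ell_n=e^{-L_n}$, where $L_n$ grows geometrically, and it takes place near the time $1/n$. It consists of a \emph{beam} of fast particles with speed about $L_n^{1/3}$, and a \emph{cloud} of slow particles with extremely small mass. The beam streams past the cloud without touching it. In suitable units, its field makes the axial coordinate of a cloud particle obey
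\[
y_{k+1}+y_{k-1}\approx10\sin(\La y_k),
\]
with $\La$ a large constant. On a large set of orbits, each step multiplies a small displacement by a factor between $3\La$ and $13\La$. We place the cloud on this set.

Suppose that cloud $n$ is slightly displaced in a second solution. After about $L_n$ steps the displacement has grown by a large power of $1/\ell_n$. The resulting dipole field displaces cloud $n-1$, which is waiting nearby, while beam $n-1$ is still too far away to be affected comparably. Then stage $n-1$ begins. We start this chain at stage $N$ and let $N\to\infty$. The initial displacement disappears in the limit, but its effect on each fixed stage does not.

\subsection{Related results}
Global classical solutions for smooth, compactly supported data are due to K.~Pfaffelmoser \cite{Pf}. Uniqueness under extra regularity or support assumptions was proved in \cite{LP,Ro}. The results closest to ours are Miot's criterion and its extensions by T.~Holding and E.~Miot \cite{HM} and by G.~Crippa, M.~Inversi, C.~Saffirio and G.~Stefani \cite{CISS}. The last of these allows, for instance, $\|\rho\|_{L^p}\le Cp\log^2p$. Nonuniqueness is known for measure-valued data in one dimension \cite{MMZ}.

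For the 2D Euler equations with unbounded vorticity, nonuniqueness was proved by M.~Vishik \cite{Vi} with a force, and recently without a force by H.~Choi \cite{Ch}, M.~Coiculescu \cite{Co}, and T.~Hou, X.~Qin, P.~Song and W.~Zhang \cite{HQSZ}. The unknown in \eqref{VP} is bounded in our example, and we do not use these results.

The picture of an error climbing through infinitely many scales in finite time goes back to E.~Lorenz \cite{Lor}. Our amplifier is a horseshoe in the sense of S.~Smale \cite{Sm}, and its linear part alternates focusing and defocusing fields as in accelerator design \cite{CS}. Fine initial structure that becomes visible only later is familiar from plasma echoes \cite{GOM}.

\subsection{Plan of the paper}
Section \ref{sec_problem} contains the main results. In Section \ref{sec_approx} we define pairs of solutions with finitely many stages. In Section \ref{sec_constr} we propagate the barriers and pass to the limit. A potential estimate and a fixed point argument are given in the Appendix.

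\section{Problem statement and main results}\label{sec_problem}
Let $\cX$ be the class of nonnegative distributional solutions of \eqref{VP}, \eqref{field} on $[0,1]$ that are weakly continuous in time and satisfy
\[
\sup_{0\le t\le 1}\Big(\|f(t)\|_{L^\infty}+\iint(1+|v|^2)f(t)\,dx\,dv+\|E(t)\|_{L^\infty}\Big)<\infty .
\]
We recall the following criterion.

\begin{theorem}[Miot \cite{Miot}]\label{thm_Miot}
For given initial data there is at most one nonnegative weak solution $f\in L^\infty(0,T;L^1\cap L^\infty)$ with $\sup_t\sup_{p\ge1}p^{-1}\|\rho(t)\|_{L^p}<\infty$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm_main}
Let $\si=1$ or $\si=-1$. There are $f^1,f^2\in\cX$ with $f^1(0)=f^2(0)$ and a sequence $t_n\downarrow0$ such that $f^1(t_n)\ne f^2(t_n)$ for every $n$. For $i=1,2$ we have $|E^i|\le1$ and
\begin{align}
\sup_{0\le t\le1}\iint e^{|x|^a+|v|^a}f^i(t)\,dx\,dv&<\infty&&(0<a<3),\label{moments}\\
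\sup_{0\le t\le1}\|\rho^i(t)\|_{L^p}&\le Cp\log^8p&&(2\le p<\infty).\label{Lp}
\end{align}
\end{theorem}

\begin{corollary}\label{cor}
Let $a>0$. Uniqueness in $\cX$ holds for all nonnegative $f_0\in L^\infty$ such that $\iint e^{c|v|^a}f_0<\infty$ for some $c>0$ if and only if $a\ge3$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item By \eqref{Lp}, the fields lie in $L^\infty(0,1;W^{1,p}_{\rm loc})$ for all finite $p$. By \cite{DL}, both solutions are therefore renormalized and transported by their regular Lagrangian flows. These properties do not restore uniqueness.
\item The growth $p$ in Theorem \ref{thm_Miot} cannot be replaced by $p^{1+\eps}$ for any $\eps>0$. We do not determine the exact power of the logarithm.
\item Only the negative half of Corollary \ref{cor} is new. The positive half is Miot's.
\end{enumerate}
\end{remark}

\section{Existence of Approximating Solutions}\label{sec_approx}
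\subsection{Parameters}
For $n\ge n_0$, where $n_0$ is large, let
\begin{gather*}
L_n=1.01^n,\quad \ell_n=e^{-L_n},\quad \eps_n=L_n^{-1},\quad \la_n=n^4L_n,\quad V_n^3=\eps_n\la_n^2=n^8L_n,\\
s_n=1/n,\quad h_n=\ell_n^{0.1},\quad R_n=2\ell_n^{0.95},\quad d_n=\ell_{n+1}^{0.7},\quad D_n=\ell_n^{3000},\\
\beta_n=\frac{D_{n+1}}{\ell_{n+1}^{2.09}},\qquad S_n=\frac{D_{n+1}}{12\pi n^6d_n^3}.
\end{gather*}
Thus $\ell_{n+1}=\ell_n^{1.01}$, and $\beta_n/S_n$ is less than a positive power of $\ell_n$. Parameters without an index refer to stage $n$. The constants $C,c$ may depend on the objects $\La,P,\chi$ fixed below, but not on $n$, $n_0$ or the number of stages. By $o(1)$ we mean a quantity that tends to zero uniformly as $n_0\to\infty$. We often use that powers of $n$ and $L$, and also $\exp(L^{4/5})$, are of size $\ell^{-o(1)}$. \emph{Axisymmetric} always refers to the $x_1$-axis.

In a rescaled time $\theta\ge0$, define periodic controls $(\alpha,\kappa)$ as follows. One period consists of four intervals of lengths $1$, $\pi/4$, $\log L$, $\pi/4$, on which
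\[
(\alpha,\kappa)=(0,1),\quad(-1,0),\quad(1,0),\quad(-1,0).
\]
We call the first interval the \emph{kick} and the other three the \emph{linear phase}. Multiplying the three transfer matrices, we find that over the linear phase the equation $\eta''=\alpha\eta$ acts by
\begin{equation}\label{linear}
(\eta,\eta')\mapsto(\eta'/\eps,-\eps\eta).
\end{equation}
During this phase $|\eta|$ is bounded by the initial value of $|\eta|+|\eta'|/\eps$, and all propagators have norm at most $1/\eps$. The equation $\eta''=-\frac12\alpha\eta$ is oscillatory on the one long interval. Hence there is an absolute constant $C_0\ge1$ such that its propagators within a period have norm at most $C_0/2$ with respect to $|\eta|+|\eta'|$.

Let $\La=(100C_0)^{400000}$. Fix a real polynomial $P$ within $1/10$ of $10\sin(\La y)$ in $C^1([-4,4])$. Let $J$ be the union of those intervals $\{|\La y-2\pi j|\le1/2\}$, $j\in\mathbb Z$, that lie in $[-1,1]$. There are at least $\La/4$ of them. Let $J'$ be the union of the concentric intervals of twice the length. Then $|P'|\le11\La$ on $[-4,4]$, and $P'\ge5\La$ in a neighborhood of $J'$. Moreover, $P<-4$ at the left endpoint and $P>4$ at the right endpoint of each component of $J$.

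Let $k_n$ be the largest integer with $\La^{k_n}S_n\le\ell^2$. Then $cL\le k_n\le3030L/\log\La$, so
\begin{equation}\label{loss}
(100C_0)^{k_n}\le\ell^{-0.01}.
\end{equation}
Put $\theta=\la(t-s_n)$, and let $I_n=[s_n,t_n]$ consist of $k_n$ periods followed by one more kick. We have
\[
t_n-s_n\le Cn^{-3},\qquad s_{n-1}-t_n=(1+o(1))n^{-2}.
\]
Choose functions $\alpha_n(t)\in[-1,1]$ and $\kappa_n(t)\in[0,1]$ with Lipschitz constant $C/h$ and support in $[s_n+h,t_n-h]$. On $I_n$ they are to agree with $\alpha,\kappa$, except within time $2h$ of the endpoints and switching times.

\subsection{Beam profiles}
For a vector $u$ making an angle $\vartheta\in(0,\pi)$ with $e_1$, let $e$ be the normalized projection of $e_1$ onto $u^\perp$. Set $e'=|u|^{-1}u\times e$ and
\[
\zeta(x,u)=\frac{x\cdot e+i\,x\cdot e'}{\sin\vartheta}\in\mathbb C .
\]
This is linear in $x$, and $\zeta(u,u)=0$, $\zeta(e_1,u)=1$. Fix a smooth axisymmetric $\chi\ge0$, supported in $\{1<|u|<2,\ |u_1|<|u|/2\}$, with $\int\chi\sin^2\vartheta\,du=1$. Let $A=\operatorname{diag}(1,-\frac12,-\frac12)$.

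\begin{lemma}\label{lem_profile}
There are an axisymmetric polynomial $H$ with $\partial_1H(ye_1)=P(y)$ and functions $0\le G_n(t,\zeta)\le C$ with the following properties. $G_n$ is supported where $s_n+h\le t\le t_n-h$ and $300\le|\zeta|\le R/\ell$. It has Lipschitz constant $C$ in $\zeta$ and $C/h$ in $t$. The density
\[
\bar\rho(t,x)=\int\chi(v/V)\,G_n\big(t,\zeta(x,v)/\ell\big)\,dv
\]
satisfies, for $|\xi|\le100$,
\[
(K*\bar\rho)(t,\ell\xi)=\ell\la^2\big(\alpha_n(t)A\xi+\eps\kappa_n(t)\nabla H(\xi)\big).
\]
\end{lemma}

\begin{proof}
For fixed $v$ the integrand is constant along lines parallel to $v$, so its field is the planar one. Hence $K*\bar\rho(\ell\xi)=\ell V^3\nabla\Psi(\xi)$, where
\[
\Psi(\xi)=\int\chi(u)\sin^2\vartheta\;\phi(\zeta(\xi,u))\,du,\qquad\phi=\frac\si{2\pi}\log|\cdot|*G_n .
\]
Write $\zeta=re^{i\varphi}$, and let $g(r)$ be supported in $r\ge300$. Expanding the logarithm shows that in the disc $|\zeta|<300$ the potential of $g(r)$ is constant, while that of $g(r)\cos k\varphi$ is
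\begin{equation}\label{modes}
-\frac\si{2k}\operatorname{Re}\zeta^k\int g(r)r^{1-k}\,dr .
\end{equation}
Let $Q'=P$. By \eqref{modes}, a finite combination of such modes, plus a large radial term, gives a smooth $G^Q\ge0$ with potential $\operatorname{Re}Q+\text{const}$ in the disc. It is supported in $300\le r\le400$ and does not depend on $n$.

Next let $0\le g\le1$ be $1$-Lipschitz, supported in $[300,R/\ell]$ and equal to $1$ on $[400,R/(2\ell)]$. Then $C_n=2L/\int g\,dr/r$ is bounded in $n$. Define
\[
G_n=C_ng(r)\big(|\alpha_n|-\si\alpha_n\cos2\varphi\big)+\kappa_nG^Q .
\]
Up to a constant, $\phi=\operatorname{Re}(\alpha_nL\zeta^2/2+\kappa_nQ)$ in the disc. The average defining $\Psi$ turns the real part of a real polynomial in $\zeta$ into an axisymmetric harmonic polynomial with the same values on the axis. Thus $\zeta^2/2$ gives $\xi\cdot A\xi/2$, and $Q$ gives the required $H$. Finally, $V^3L=\la^2$ and $V^3=\eps\la^2$.
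\end{proof}

\subsection{Particle trajectory method}\label{sec_traj}
Fix $N\ge n_0$. We work on the time interval $[s_N,1]$, with stages $n_0\le n\le N$. Statements about other stages are void.

Call a family $(\rho^{b,i}_n,\rho^{c,i}_n)$, $i=1,2$, \emph{admissible} if its members are continuous, nonnegative, axisymmetric, supported in $|x|\le4V_N$, and satisfy at all times
\begin{equation}\label{admissible}
\rho^{b,i}_n\le C_1V_n^3,\qquad\int\rho^{b,i}_n\le\ell_n^{1.8},\qquad\rho_n^{c,i}\le\ell_n^{2980},\qquad\int\rho_n^{c,i}\le\ell_n^{2980}.
\end{equation}
Here $C_1=200\sup\chi\,\sup_n\|G_n\|_\infty$. Since $|K*\rho|\le C\|\rho\|_\infty^{2/3}\|\rho\|_1^{1/3}$,
\begin{equation}\label{crude}
|K*\rho^{b,i}_n|\le\ell_n^{1/2},\qquad|K*\rho_n^{c,i}|\le C\ell_n^{2980}.
\end{equation}
The total fields $E^i=\sum_nK*(\rho_n^{b,i}+\rho_n^{c,i})$ are thus bounded by $1$. They are log-Lipschitz, with a constant depending on $N$. Let $X^i(t,\bz)$ solve $\ddot X^i=E^i(t,X^i)$ with position and velocity $\bz\in\R^6$ at time $s_N$. These flows preserve volume in phase space.

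Let $F_n$ be the part of $E^1$ generated by the stages $m<n$. The \emph{center} of stage $n$ is the solution of
\[
\ddot c_n=F_n(t,c_n),\qquad c_n(s_N)=d_ne_1,\qquad\dot c_n(s_N)=0 .
\]
It lies on the axis, and $|c_n|,|\dot c_n|,|\ddot c_n|\le1$. We now use the trajectories to define initial data.

\emph{Beams.} Suppose that at some time $t^*\in I_n$ the vectors $b=X^1-c_n$ and $u=\dot X^1-\dot c_n$ satisfy $b\cdot u=0$, $|b|\le1$ and $|u|\ge V$. The relative acceleration is at most $2$, so $(X^1-c_n)\cdot(\dot X^1-\dot c_n)$ has positive derivative on the whole time interval. Hence $t^*$ is unique and is the time of closest approach. Set
\[
f_n^b(\bz)=\chi(u/V)\,G_n\big(t^*,\zeta(b,u)/\ell\big),
\]
and $f^b_n(\bz)=0$ if there is no such time. \emph{Beam $n$} is the set $\{f_n^b>0\}$.

\emph{Clouds.} On $I_n$ write $\xi=(X^1-c_n)/\ell=(\xi_1,\xi_\perp)$, and let primes denote $\theta$-derivatives. Let $y_k,w_k,q_k$, for $0\le k\le k_n$, be the values after $k$ periods of
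\[
y=\xi_1,\qquad w=\xi_1'/\eps,\qquad q=|\xi_\perp|+|\xi_\perp'| .
\]
Consider the conditions
\begin{equation}\label{tight}
\begin{gathered}
\max_{t\le s_{n-2}}|X^1-c_n|\le\ell^{0.9},\qquad\max_{I_n}|\xi|\le25,\\
y_k\in J,\qquad|w_k|\le\tfrac32,\qquad q_k\le\tfrac12\ell^{0.05}\qquad(0\le k\le k_n),
\end{gathered}
\end{equation}
and their relaxed version
\begin{equation}\label{loose}
\begin{gathered}
\max_{t\le s_{n-2}}|X^1-c_n|\le2\ell^{0.9},\qquad\max_{I_n}|\xi|\le50,\\
y_k\in J',\qquad|w_k|\le2,\qquad q_k\le\ell^{0.05}\qquad(0\le k\le k_n).
\end{gathered}
\end{equation}
Let $\chi_n(\bz)\in[0,1]$ be a product of fixed Lipschitz cutoffs of these finitely many quantities, equal to $1$ under \eqref{tight} and to $0$ unless \eqref{loose} holds. \emph{Cloud $n$} is the set $\{\chi_n>0\}$.

On cloud $N$ only, we start $X^2$ from $\bz+(S_Ne_1,0)$ instead of $\bz$. This is the sole difference between the two initial data. Write $\de X=X^2-X^1$ and set
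\begin{equation}\label{cloud}
f^c_n=\frac{D_n\,\chi_n}{\max\big\{\ell^{10},\ \int\chi_n\,|\de\dot X_1(t_n)|\,d\bz\big\}}\le\ell^{2990}.
\end{equation}
This normalization prevents the gap between our two barriers from accumulating over the stages.

\begin{lemma}\label{lem_beam}
The trajectories $X=X^1$ of beam $n$ satisfy
\begin{equation}\label{line}
\begin{gathered}
X-c_n=b+(t-t^*)u+O(|t-t^*|^2),\qquad|b|\le R,\\
|X-c_n|\ge\max\{250\ell,\ V|t-t^*|/2\}.
\end{gathered}
\end{equation}
For $r\ge R$, the mass of the beam within distance $r$ of $c_n(t)$ is at most $CV^3R^2r$. Its spatial density is at most $CV$ where $|x-c_n|\ge\ell^{3/4}$.
\end{lemma}

\begin{proof}
The bounds \eqref{line} follow from the bound on the acceleration, from $b\perp u$, and from $|b|=|\zeta(b,u)|\sin\vartheta$. Consider the particles whose $t^*$ lies in a given interval of length $R/V$. During that interval they occupy a set of volume $CR^3V^3$ in phase space, which bounds their mass. Particles within distance $r$ of $c_n(t)$ have $|t-t^*|\le2r/V$, and this range is covered by $Cr/R$ such intervals.

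If $|X-c_n|\ge\ell^{3/4}$, then $|t-t^*|\ge c\ell^{3/4}/V\ge R$. Hence $\dot X-\dot c_n=(X-c_n)/(t-t^*)+O(1)$. At a given position, the velocity is thus confined to a tube of radius $C$ and length $CV$.
\end{proof}

\begin{theorem}\label{thm_fixed}
There is an admissible family for which $\rho_n^{b,i}(t)$ and $\rho_n^{c,i}(t)$ are the push-forwards of $f_n^b\,d\bz$ and $f_n^c\,d\bz$ under $X^i(t,\cdot)$.
\end{theorem}

The proof is in the Appendix. For this family, transporting $\sum_n(f_n^b+f_n^c)$ by the two flows gives two solutions $f^{1,N},f^{2,N}$ of \eqref{VP}, \eqref{field} on $[s_N,1]$.

\section{Construction of Nonunique Solutions}\label{sec_constr}
From now on we use the family of Theorem \ref{thm_fixed}. Positions of beams and clouds refer to the first solution unless stated otherwise. We begin by describing its field near the centers.

For $t\le s_{j-2}$, let $U_j(t)$ be the ball of radius $3\ell_j^{0.9}$ about $c_j(t)$. By \eqref{loose} it contains cloud $j$. Define
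\[
\widehat E_j=E^1-F_j-\mathbf 1_{I_j}(t)\,K*\rho^{b,1}_j .
\]

\begin{lemma}\label{lem_geometry}
Let $t\le s_{j-2}$.
\begin{enumerate}
\item[(a)] For $m<j$ we have $c_j-c_m=-(1+o(1))d_me_1$.
\item[(b)] If $i\ne j$ or $t\notin I_j$, then for $x\in U_j$ and $x'\in\supp\rho_i^{b,1}$,
\begin{equation}\label{safe}
|x-x'|\ge c\big(|x'-c_i|+\ell_i^{0.72}\big).
\end{equation}
\item[(c)] On $U_j$ we have $|\nabla F_j|\le1$ and $|\widehat E_j|\le\ell_j^{1.1}$.
\item[(d)] If $s_n\le t\le s_{n-1}$ and $|j-n|\le1$, then for $x,\tilde x\in U_j$,
\[
|\widehat E_j(x)-\widehat E_j(\tilde x)|\le|x-\tilde x|+CD_{n+1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{line}, a point $x$ satisfies \eqref{safe} for all $x'$ in beam $i$ in each of these cases:
\begin{enumerate}
\item[(i)] $|x-c_i|\ge\ell_i^{0.72}$, and $x-c_i$ makes an angle at most $\pi/8$ with the axis;
\item[(ii)] $t\notin I_i$ and $|x-c_i|\le h_i$;
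\item[(iii)] $t\ge s_{i-1}$ and $|x|\le2$.
\end{enumerate}
In case (i) we use that beam velocities make an angle at least $\pi/4$ with the axis. In cases (ii) and (iii), the beam is at distance at least $V_ih_i/2$ and $V_i/(4i^2)$ from $c_i$, respectively. When \eqref{safe} holds, the mass bound of Lemma \ref{lem_beam}, summed over dyadic shells, gives
\begin{equation}\label{safe2}
|K*\rho_i^{b,1}(x)|\le\ell_i^{1.15},\qquad|\nabla K*\rho_i^{b,1}(x)|\le\ell_i^{0.4}.
\end{equation}

We prove (a) by continuity in time, for all pairs $m<j$ at once. Assume that $|c_j-c_m+d_me_1|\le d_m/10$ has held so far for each pair, within its range $t\le s_{j-2}$. For $i<m$, all points within $2d_m$ of $c_m$ satisfy (i), because $d_m=o(d_i)$ and $d_i\gg\ell_i^{0.72}$. These points are also at distance at least $d_i/2$ from cloud $i$. Hence $|\nabla F_m|\le1$ there. Similarly $c_j$ satisfies (i) for $m\le i<j$, so $|(F_j-F_m)(c_j)|\le\ell_m^{1.1}$ by \eqref{safe2} and \eqref{crude}. It follows that $|\ddot c_j-\ddot c_m|\le3d_m$. Since $t=o(1)$ and $d_j=o(d_m)$, this improves the assumption to (a). We have also proved the first bound in (c).

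For (b), use (i) if $i<j$, or if $i>j$ and $t\le s_{i-2}$. Use (iii) if $i>j$ and $t>s_{i-2}$, and use (ii) if $i=j$. The second bound in (c) now follows from \eqref{safe2} and \eqref{crude}.

In (d), the beams and the clouds $j<m\le n+1$ contribute $o(1)|x-\tilde x|$, by \eqref{safe2} and (a). The clouds $m\ge n+2$ have total field at most $D_{n+1}$, by \eqref{crude}. For cloud $j$ itself, apply Lemma \ref{lem_potential}(a) with $\de=|x-\tilde x|+D_{n+1}$. This gives the bound $C\ell_j^{2980}L_n\de$.
\end{proof}

\begin{lemma}\label{lem_cavity}
On $I_n$, and while $|\xi|\le100$, the trajectories of $E^1$ satisfy
\begin{equation}\label{ode}
\xi''=\alpha A\xi+\eps\kappa\nabla H(\xi)+\cR(\theta,\xi).
\end{equation}
Here $\cR_\perp=0$ on the axis, and
\[
|\cR|\le r(\theta),\qquad|\cR(\theta,\xi)-\cR(\theta,\tilde\xi)|\le r(\theta)|\xi-\tilde\xi|+\frac{CD_{n+1}}{\ell\la^2},
\]
where the integral of $r$ over any period is $o(\eps^2)$.
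\end{lemma}

\begin{proof}
Use positions and velocities relative to $c_n$, and put $r_0=\ell^{3/4}$. A particle with $|x|\le r_0$ and $V/2\le|v|\le3V$ at time $t$ has
\[
t^*=t+O(r_0/V),\qquad u=v+O(r_0),\qquad b=x+(t^*-t)v+O(r_0^2).
\]
On the support of $\chi$, therefore, $\zeta(b,u)=\zeta(x,v)+O(r_0^2)$. If the closest approach does not fall in $I_n$, then $G_n(t,\cdot)=0$ and the particle is not in the beam. Hence, for $|x|\le r_0$,
\[
|\rho_n^{b,1}-\bar\rho|\le CV^3(r_0^2/\ell+r_0/h)\le CV^3\ell^{1/2}.
\]
Both densities vanish for $|x|<250\ell$, and both have mass at most $CV^3R^2r$ in the ball of radius $r\ge R$. On $|x|\le100\ell$ their fields thus differ by at most
\[
CV^3(\ell^{1/2}r_0+R^2/r_0)\le\ell^{1.1},
\]
and the gradients differ by at most $CV^3(\ell^{1/2}L+R^2/r_0^2)\le\ell^{0.3}$.

Now combine Lemma \ref{lem_profile} with Lemma \ref{lem_geometry}(c),(d), recalling that $\ddot c_n=F_n(c_n)$. We may take $r=C\la^{-2}$, except on a set of measure $C\la h$ per period where the controls were smoothed. There we take $r=C$. A period has length at most $n$, and $\la^{-2}=n^{-8}\eps^2$. The statement about $\cR_\perp$ follows from axisymmetry.
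\end{proof}

\begin{lemma}\label{lem_period}
Let $\xi$ solve \eqref{ode}, with $|y|,|w|\le3$ and $q\le2\ell^{0.05}$ at the start of a period. Then $|\xi|\le25$ during the period, and the values at its end satisfy
\begin{equation}\label{map}
y_+=w+P(y)+o(1),\qquad w_+=-y+o(1),\qquad q_+\le C_0q+D_{n+1}/\ell .
\end{equation}
Let $\tilde\xi$ obey the same initial bounds, and solve \eqref{ode} with an additional force of size at most $\Gamma/(\ell\la^2)$, where $D_{n+1}\le\Gamma\le\ell^2$. Write $\de\xi=\tilde\xi-\xi$, $\de q=|\de\xi_\perp|+|\de\xi_\perp'|$ and $\|\de\|=|\de y|+|\de w|+\de q$, the last taken at the start of the period. Then, with $\cE=o(1)\|\de\|+Cn^{-7}\Gamma/\ell$,
\begin{equation}\label{diffmap}
\begin{gathered}
|\de y_+-\de w-P(\tilde y)+P(y)|+|\de w_++\de y|\le\cE,\\
\de q_+\le C_0\de q+\eps^2\cE,\qquad\sup|\de\xi|\le C\|\de\|+\cE .
\end{gathered}
\end{equation}
The bound on $\de q_+$ also holds at the end of the kick. At that moment $\de w$ has increased by $P(\tilde y)-P(y)+O(\cE)$.
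\end{lemma}

\begin{proof}
By axisymmetry, $\nabla_\perp H$ and $\nabla_\perp\partial_1H$ are $O(|\xi_\perp|)$, and so are $\partial_1H-P(\xi_1)$ and $\partial_1^2H-P'(\xi_1)$. The transverse part of \eqref{ode} is therefore $\xi_\perp''=-\frac12\alpha\xi_\perp$, up to an error
\[
(C\eps\kappa+r)|\xi_\perp|+CD_{n+1}/(\ell\la^2).
\]
This gives the bound on $q$, throughout the period.

During the kick, $y'=\eps w$ and $w'=\partial_1H+\cR_1/\eps$. So $y$ changes by $O(\eps)$, and $w$ changes by $P(y)+o(1)$. During the linear phase, a force $g$ changes $(\xi_1,\xi_1')$ by at most $C\eps^{-1}\int|g|$. It thus changes $(y,w)$ by at most $C\eps^{-2}\int|g|$, which is $o(1)$ for $g=\cR_1$. Now \eqref{linear} gives \eqref{map} and $|\xi|\le3+3+11+o(1)$. The same reasoning confines $\tilde\xi$ and gives $|\tilde\xi_\perp|\le C\ell^{0.05}$.

For the difference, the remainder and the additional force together have integral at most
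\[
o(\eps^2)\sup|\de\xi|+C\eps^2n^{-7}\Gamma/\ell
\]
over the period. During the kick, $\de y$ changes by $O(\eps)\sup|\de w|$. By the mean value theorem, the term $\partial_1H(\tilde\xi)-\partial_1H(\xi)$ then equals $P(\tilde y)-P(y)+O(\cE)$, with $y,\tilde y$ the initial values. In the transverse equation, $\eps\nabla_\perp H$ contributes $O(\eps)|\de\xi_\perp|+O(\ell^{0.05})|\de\xi_1|$. Apply Duhamel's formula in the linear phase as before. The term $o(1)\sup|\de\xi|$ is absorbed in the bound for $\sup|\de\xi|$, and the remaining estimates follow.
\end{proof}

\begin{lemma}\label{lem_volume}
$\int\chi_n\,d\bz\ge\ell^7$.
\end{lemma}

\begin{proof}
We parametrize trajectories by their state at time $s_n$. Fix $w_0,\xi_\perp,\xi_\perp'$ with $|w_0|\le1$ and $q_0\le\ell^{0.1}$, and let $y_0$ vary. As long as $y_0,\dots,y_k\in J$, \eqref{map} and \eqref{loss} give $|w_k|\le1+o(1)$ and $q_k\le\ell^{0.08}$.

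Suppose that $y_0,\dots,y_k\in J$ on some interval of values of $y_0$, and that $y_k$ runs from one end of a component of $J$ to the other. By \eqref{map}, $y_{k+1}$ takes values below $-1$ and above $1$ on this interval. So for each component of $J$ there is a subinterval on which $y_{k+1}$ stays in that component and runs across it. By induction we obtain at least $(\La/4)^{k_n+1}$ disjoint intervals on which all $y_k$ lie in $J$ and $y_{k_n}$ varies by $1/\La$.

Apply \eqref{diffmap} with $\Gamma=D_{n+1}$ to the endpoints of such an interval. If its length is $\eta$, we get
\[
1/\La\le(13\La)^{k_n}(\eta+2D_{n+1}/\ell).
\]
Since $(13\La)^{-k_n}\ge S_n\ell^{-1.99}\gg D_{n+1}/\ell$, we have $\eta\ge(13\La)^{-k_n}/(2\La)$. The total length is at least $52^{-k_n}/8\ge\ell^{0.02}$.

These trajectories satisfy all of \eqref{tight}. Indeed, at $s_n$ and $t_n$ their position and velocity relative to $c_n$ are $O(\la\ell)$. Outside $I_n$, Lemma \ref{lem_geometry}(c) gives $|\ddot X-\ddot c_n|\le|X-c_n|+\ell^{1.1}$ while $X\in U_n$, so $|X-c_n|\le C\la\ell$. Integrating over the other five variables gives a volume of at least $c\,\eps\la^3\ell^{6}\ell^{0.4}\ell^{0.02}\ge\ell^7$.
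\end{proof}

We turn to the comparison of the two solutions.

\begin{definition}
The pair of solutions is \emph{controlled at stage $n$} if the following holds at time $s_n$.
\begin{enumerate}
\item[(C1)] $|\de X|+|\de\dot X|\le\beta_n$ on the beams $m\le n+900$ and the clouds $m\le n-1$.
\item[(C2)] There is $\varsigma\in\{-1,1\}$ such that on cloud $n$,
\[
|\de X-\varsigma S_ne_1|\le S_n/10,\qquad|\de\dot X|\le10n^2S_n .
\]
\item[(C3)] On cloud $n+1$, $|\de X|+|\de\dot X|\le\ell_{n+1}^{1.8}$, and $\int f^c_{n+1}(|\de X|+|\de\dot X|)\,d\bz\le2D_{n+1}$.
\end{enumerate}
\end{definition}

By construction the pair is controlled at stage $N$. For times in $[s_n,s_{n-1}]$ we divide the particles into three groups.
\begin{itemize}
\item The beams $m>n+900$ and the clouds $m\ge n+2$ are \emph{negligible}. By \eqref{crude} and $1.01^{900}>7000$, their total field is at most $CD_{n+1}$ in either solution.
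\item The beams $m\le n+900$ and the clouds $m\le n-2$ are \emph{passive}. Let $\Delta(t)$ be $\beta_n$ plus the supremum of $|\de X|$ over these particles and over $[s_n,t]$.
\item For the three remaining clouds $j=n-1,n,n+1$, let
\[
\Xi_j(t)=\sup_{\text{cloud }j}\ \sup_{[s_n,t]}|\de X|,\qquad M_j(t)=\int f_j^c\sup_{[s_n,t]}|\de X|\,d\bz .
\]
\end{itemize}

\textbf{General Hypothesis.} In Lemmas \ref{lem_passive}--\ref{lem_barrier} the pair is controlled at stage $n$. We let $t^\sharp\le s_{n-1}$ be the largest time up to which $\Delta,\Xi_{n-1},\Xi_n,\Xi_{n+1}\le\ell^{1.4}$, and we consider $s_n\le t\le t^\sharp$.

\begin{lemma}\label{lem_passive}
Both $\Delta(t)$ and the values of $|\de\dot X(t)|$ on passive particles are at most
\[
e^{L^{4/5}}\Big(\beta_n+\ell^{-2.08}\big(M_{n-1}+M_n+M_{n+1}\big)(t)\Big).
\]
The passive particles contribute at most $L^3\Delta$ to $|E^2-E^1|$ at any point.
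\end{lemma}

\begin{proof}
In both solutions the passive density is at most $CV^3$. In the first solution it is at most $CV$, apart from the part of beam $n$ within $\ell^{3/4}$ of $c_n$. This follows from Lemma \ref{lem_beam}, since every other beam $i$ is at distance at least $h_i$ from $c_i$. Also $\log(1/\Delta)\le CL$. By Lemma \ref{lem_potential}(a), the passive particles contribute at most
\[
C\Delta\big(V^3+LV+LV^3\,\mathbf 1_{\{|x^1-c_n|\le2\ell^{3/4}\}}\big)\le\Delta\big(L^{3/2}+\tfrac12L^3\,\mathbf 1_{\{|x^1-c_n|\le2\ell^{3/4}\}}\big)
\]
to $|E^2(x^2)-E^1(x^1)|$ whenever $|x^1-x^2|\le\Delta$. This proves the last assertion. Along a passive trajectory, the indicator is nonzero for a time at most $C\ell^{3/4}$ if the particle is in beam $n$. Otherwise it vanishes, by Lemma \ref{lem_geometry}(a),(b).

Next let $\varrho(t)$ be the distance from a passive particle to one of the three remaining clouds. For beam $n$ we have $\varrho\ge c(|X^1-c_n|+\ell)$. This follows from \eqref{safe}, or from \eqref{line} and \eqref{loose} in the case of cloud $n$ during $I_n$. For the other beams $\varrho\ge ch$, and for passive clouds $\varrho\ge d_{n-2}/2$. In every case $\varrho\gg\ell^{1.4}$. Since $d_{n-2}^{-3}=\ell^{-2.1/1.01}$,
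\[
\int\varrho^{-3}\,dt\le C\ell^{-2}+Cd_{n-2}^{-3}\le\ell^{-2.08}.
\]
By Lemma \ref{lem_potential}(b), cloud $j$ thus changes $\de\dot X$ by at most $C\ell^{-2.08}M_j+o(1)\Delta$.

Let $Z(t)$ be the expression in large parentheses in the statement. It is nondecreasing. Adding the negligible particles and using (C1), we obtain
\[
|\de\dot X(t)|\le CZ(t)+o(1)\Delta(t)+L^{3/2}\int_{s_n}^t\Delta\,ds .
\]
Integrating again and absorbing the small term gives
\[
\Delta(t)\le CZ(t)+2L^{3/2}\int_{s_n}^t(t-s)\Delta(s)\,ds .
\]
Hence $\Delta\le CZ\exp(2L^{3/4})$, and both bounds follow.
\end{proof}

\begin{lemma}\label{lem_clouds}
On the clouds $n\pm1$, and on cloud $n$ for $t\ge t_n$,
\begin{equation}\label{idle}
|\de\ddot X|\le2|\de X|+2\ell^{2900}.
\end{equation}
Moreover $\Delta,\Xi_{n-1}\le\ell^{2800}$, $\Xi_{n+1}\le C\ell_{n+1}^{1.8}$ and $M_{n-1}+M_{n+1}\le CD_{n+1}$. On cloud $n$,
\begin{equation}\label{forcing}
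|(E^2-E^1)(X^2)|\le Cn^6S_n+\ell^{2900}\,\Xi_n(t).
\end{equation}
\end{lemma}

\begin{proof}
The mass and the density of each of the three clouds are at most $\ell_{n-1}^{2980}\le\ell^{2950}$. Lemma \ref{lem_passive} therefore gives $\Delta\le\ell^{2940}$, and then $|E^2-E^1|\le\ell^{2900}$ everywhere. For a particle of cloud $j$, both $X^1$ and $X^2$ lie in $U_j$, and
\begin{equation}\label{split}
\de\ddot X=\big[E^1(X^2)-E^1(X^1)\big]+(E^2-E^1)(X^2).
\end{equation}
Outside $I_j$ the bracket is at most $2|\de X|+CD_{n+1}$, by Lemma \ref{lem_geometry}(c),(d). This proves \eqref{idle}. Integrating it from (C1) and (C3) gives the bounds on $\Xi_{n\pm1}$ and $M_{n\pm1}$.

For a finer estimate at a point of $U_j$, apply Lemma \ref{lem_potential}(a) to cloud $j$ itself. We obtain
\begin{equation}\label{finer}
E^2-E^1=\sum_{j'}K*(\rho_{j'}^{c,2}-\rho_{j'}^{c,1})+O\big(L^3\Delta+D_{n+1}+\ell^{2940}\,\Xi_j\big),
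\end{equation}
where $j'$ runs over the other two clouds. By Lemma \ref{lem_potential}(b), the term with index $j'$ is at most $CM_{j'}d_{\min(j,j')}^{-3}$. For $j=n$ the sum is thus at most $CD_{n+1}d_n^{-3}\le Cn^6S_n$. Finally $M_n\le\ell^{2980}\Xi_n$, so Lemma \ref{lem_passive} gives $L^3\Delta\le S_n+\ell^{2940}\Xi_n$. This proves \eqref{forcing}.
\end{proof}

The next lemma contains the two barriers. The lower one produces the growth. The upper one keeps the feedback term $\Xi_n$ in \eqref{forcing} below the displacement of every single particle of the cloud.

\begin{lemma}\label{lem_barrier}
We have $t^\sharp=s_{n-1}$. On cloud $n$, for $0\le k\le k_n$,
\begin{equation}\label{barriers}
\tfrac12(3\La)^kS_n\le\varsigma\,\ell\,\de y_k\le2(13\La)^kS_n .
\end{equation}
The function $W(\bz)=\varsigma\,\de\dot X_1(t_n,\bz)$ satisfies $\ell^2\le W\le\ell^{1.9}$ on cloud $n$, and
\begin{equation}\label{dipole}
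\int f_n^c\,W\,d\bz=D_n,\qquad\de X(t)=\varsigma W\big[(t-t_n)_+e_1+O(n^{-4})\big]\quad(s_n\le t\le s_{n-1}).
\end{equation}
For $t\ge t_n$ we also have $|\de\dot X|\le(1+o(1))W$.
\end{lemma}

\begin{proof}
We prove \eqref{barriers} by induction on $k$, together with
\begin{equation}\label{cone}
|\de w_k|\le|\de y_k|,\qquad\de q_k\le(2^{-k}+\eps^2)|\de y_k|,
\end{equation}
and the bound $\Xi_n\le C(13\La)^kS_n$ up to the start of period $k$. For $k=0$ these follow from (C2), because $\eps\la=n^4$.

By \eqref{loose} and the induction hypothesis, Lemma \ref{lem_period} applies to $X^1$ and $X^2$, with $\Gamma$ the right-hand side of \eqref{forcing}. Thus
\[
\cE\le o(1)|\de y_k|+Cn^{-1}S_n/\ell+\ell^{2899}\,\Xi_n .
\]
Take the supremum over the cloud in the last inequality of \eqref{diffmap} and absorb the term with $\Xi_n$. This gives $\Xi_n\le C(13\La)^kS_n$ during the next period, as far as it lies before $t^\sharp$. By \eqref{loss} this bound is at most $C\ell^{1.99}$. Together with Lemma \ref{lem_clouds}, it shows that $t^\sharp$ is not reached in that period.

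Again by \eqref{loss}, $\Xi_n$ is at most $C\ell^{-0.01}$ times the lower barrier in \eqref{barriers}. Hence $\cE=o(1)|\de y_k|$ for every particle of the cloud. Since $y_k\in J'$ and $|\de y_k|\le\ell^{0.9}$, the difference quotient of $P$ lies in $[5\La,11\La]$. Now \eqref{diffmap} gives
\[
3\La\le\de y_{k+1}/\de y_k\le13\La ,
\]
as well as \eqref{cone} for $k+1$. This completes the induction.

The same argument applies to the final kick. It gives
\[
3\La\le\frac{W}{n^4\ell\,|\de y_{k_n}|}\le13\La,\qquad\sup_{I_n}|\de X|\le Cn^{-4}W,\qquad|\de\dot X_\perp(t_n)|\le C\eps W,
\]
where we used $2^{-k_n}\le\eps^2$. By the choice of $k_n$ and \eqref{loss}, $\ell^2\le W\le\ell^{1.9}$. For $t\ge t_n$ we integrate \eqref{idle} over a time at most $2n^{-2}$. This gives the formula for $\de X$, the bound on $\de\dot X$, and $t^\sharp=s_{n-1}$.

Finally, $\int\chi_nW\ge\ell^9$ by Lemma \ref{lem_volume}. So the maximum in \eqref{cloud} is attained by the integral, and $\int f_n^cW=D_n$.
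\end{proof}

\begin{theorem}\label{thm_control}
If $n_0$ is sufficiently large, then for every $N\ge n_0$ the pair is controlled at all stages $n_0\le n\le N$.
\end{theorem}

\begin{proof}
Assume control at stage $n>n_0$. We verify the conditions at stage $n-1$. Condition (C3) follows from Lemma \ref{lem_barrier}. That lemma also gives $M_n\le Cn^{-2}D_n$. By Lemmas \ref{lem_passive} and \ref{lem_clouds}, the passive displacements and their velocities are at most $\ell^{-2.085}D_n\ll\beta_{n-1}$. This proves (C1).

For (C2), put $d=d_{n-1}$ and consider a particle of cloud $n-1$. By Lemma \ref{lem_geometry}(a), its position relative to any particle of cloud $n$ is $d(e_1+o(1))$, in either solution. We have
\[
-\nabla K(de_1)\,e_1=\frac{\si}{2\pi d^3}\,e_1 .
\]
So \eqref{dipole} and the mean value theorem give
\[
K*(\rho_n^{c,2}-\rho_n^{c,1})(X^2)=\frac{\si\varsigma D_n}{2\pi d^3}\big[(t-t_n)_+e_1+o(n^{-2})\big].
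\]
The other terms in \eqref{finer} are at most $\beta_{n-1}$, which is $o(n^{-2}D_nd^{-3})$. The bracket in \eqref{split} is at most $2|\de X|+CD_{n+1}$, and the data at time $s_n$ are at most $\beta_n$. Integrating \eqref{split} over $[s_n,s_{n-1}]$, and using $s_{n-1}-t_n=(1+o(1))n^{-2}$, we find
\[
\de X(s_{n-1})=\frac{\si\varsigma D_n}{12\pi n^6d^3}\,(e_1+o(1))=\si\varsigma S_{n-1}(e_1+o(1)),
\]
and $|\de\dot X(s_{n-1})|\le(3+o(1))n^2S_{n-1}$. This is (C2), with the sign $\si\varsigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We first collect bounds that are uniform in $N$. In both solutions, beam $m$ has $V_m/2\le|v|\le3V_m$ and $|x|\le4V_m$. The clouds have $|v|\le4$ and $|x|\le6$. Since $V_m$ grows geometrically, only boundedly many beams overlap in velocity, so $f^{i,N}\le C$. For $a<3$ we have $V_m^a=o(L_m)$, and hence
\[
\iint e^{|x|^a+|v|^a}f^{i,N}\le C+\sum_me^{2(4V_m)^a}e^{-1.8L_m}<\infty .
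\]
Interpolation in \eqref{admissible} gives, for $p\ge2$,
\[
\|\rho^{i,N}\|_{L^p}\le C\sum_mm^8L_me^{-L_m/p}\le Cp\log^8p .
\]

Extend $f^{i,N}$ to $[0,s_N]$ as a constant in time. Since $|E^{i,N}|\le1$, the equation makes $f^{i,N}$ weakly equicontinuous in time. Along a subsequence, $f^{i,N}(t)\rightharpoonup f^i(t)$ weakly-$*$ for every $t\in[0,1]$. By the uniform bounds, $\rho^{i,N}(t)$ converges weakly in $L^1$ and $L^4$, and $E^{i,N}(t)$ converges locally uniformly to $K*\rho^i(t)$. Therefore $f^i\in\cX$, and \eqref{moments}, \eqref{Lp} and $|E^i|\le1$ hold. The initial data agree, because
\[
\|f^{1,N}(0)-f^{2,N}(0)\|_{L^1}\le2\ell_N^{2980}\to0 .
\]

Fix $n\ge n_0$. Let $0\le\psi\le1$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
\[
\varphi_N(x,v)=v_1\,\psi\big(4|x-c_n(t_n)|/d_n\big)\,\psi(|v|/10).
\]
At time $t_n$, in both solutions, $\varphi_N=v_1$ on cloud $n$, and $\varphi_N=0$ on all beams and on all other clouds $m\le n+1$. The remaining clouds have total mass at most $D_{n+1}$. By Theorem \ref{thm_control} and \eqref{dipole},
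\[
\Big|\iint\varphi_N\,(f^{2,N}-f^{1,N})(t_n)\,dx\,dv\Big|\ge D_n-20D_{n+1}\ge D_n/2 .
\]
The points $c_n(t_n)$ depend on $N$ but are bounded, so $\varphi_N$ converges in $L^1$ along a further subsequence. Hence $f^1(t_n)\ne f^2(t_n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $a<3$, apply \eqref{moments} with an exponent between $a$ and $3$. For $a\ge3$ we recall how Theorem \ref{thm_Miot} applies. Let $f\in\cX$ have data satisfying \eqref{cubic}, and let $B=\|E\|_\infty$. If $\phi$ is smooth, bounded, nondecreasing and constant on $(-\infty,1]$, then $\iint\phi(|v|-Bt)f$ is nonincreasing in time. So $g=\int e^{c'|v|^3}f\,dv$ is bounded in $L^1(\R^3)$ for some $c'>0$. Splitting the velocity integral at $c'|v|^3=\log(1+g)$ gives $\rho\le C\log(1+g)\le Cp\,g^{1/p}$. Thus $\|\rho\|_{L^p}\le Cp$.
\end{proof}

\section{Appendix: Potential Estimate and Fixed Point Argument}
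The first lemma is a standard estimate, in the form used above.

\begin{lemma}\label{lem_potential}
Let the maps $Y^1,Y^2$ push a finite measure $\nu$ forward to densities $\rho^1,\rho^2\le M$. Suppose that $|Y^1-Y^2|\le\de$ almost everywhere and $|x^1-x^2|\le\de$. Let $T=|K*\rho^2(x^2)-K*\rho^1(x^1)|$.
\begin{enumerate}
\item[(a)] We have
\[
T\le C\de\Big(M+\int_{|x^1-x|\ge\de}\frac{\rho^1(x)}{|x^1-x|^3}\,dx\Big).
\]
\item[(b)] If $\varrho=\operatorname{dist}(x^1,\supp\rho^1)\ge4\de$, then
\[
T\le C\varrho^{-3}\int\big(|x^2-x^1|+|Y^2-Y^1|\big)\,d\nu .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Integrate $K(x^2-Y^2)-K(x^1-Y^1)$ against $\nu$. Where $|x^1-Y^1|\ge4\de$, use the mean value theorem and $|\nabla K(x)|\le C|x|^{-3}$. This gives (b) and the integral in (a). Elsewhere $|x^i-Y^i|\le6\de$ for both $i$, and each of the two terms contributes at most $CM\de$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fixed}]
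The admissible families form a nonempty, closed, bounded, convex set in the uniform norm. Let $\mathcal G$ send a family to the push-forwards of the data $f_n^b,f_n^c$ that it defines in Section \ref{sec_traj}.

All the definitions commute with rotations about the axis, so the new densities are axisymmetric. Since $|E^i|\le1$, beam $n$ has $|v|\le3V_n$ and $|x|\le4V_n$ under both flows. This gives the density bound in \eqref{admissible}. Lemma \ref{lem_beam} with $r=5V_n$ bounds the mass by $CV_n^4R_n^2\le\ell_n^{1.8}$. By \eqref{loose}, cloud $n$ has $|v|\le4$ and $|x|\le6$ under both flows, so the remaining bounds follow from \eqref{cloud}.

For fixed $N$, the fields $E^i$ and $F_n$ have a common log-Lipschitz modulus, by Lemma \ref{lem_potential}(a). Osgood's lemma shows that the flows and their inverses are equicontinuous on bounded sets. It also shows that the flows and the centers depend continuously on the family.

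The quantities in \eqref{tight} are uniformly continuous functions of the trajectory and the center in $C^1$. So is the value of $f^b_n$, because $t^*$ is a transversal zero and the profile vanishes near the boundary of the set where $t^*$ is defined. The denominator in \eqref{cloud} is continuous and bounded below. The data $f_n^b,f_n^c$ are therefore equicontinuous, have uniformly bounded supports, and depend continuously on the family. The same is true of the transported functions and of their integrals in $v$.

Thus $\mathcal G$ is a continuous self-map of the admissible set, and its image is relatively compact by the Arzel\`a--Ascoli theorem. Schauder's theorem gives a fixed point.
\end{proof}

\end{document}
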